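\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Conj}{Conjecture}[section]
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\D{\mathcal D}
\def\cR{\mathcal R}
\def\cC{\mathcal C}
\def\cF{\mathcal F}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cS{\mathcal S}
\def\1{{\bf 1}}
\def\y{{\bf y}}
\def\h{{\bf h}}

\begin{document}
\title[Polynomial progressions with a prime variable]{Bounds for sets without polynomial progressions in a prime variable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11B30; Secondary 11P32, 11J54}

\begin{abstract}
Let $\psi_1,\ldots,\psi_m$ be distinct non-zero polynomials with
rational coefficients, all vanishing at $0$. We prove that there is
$c>0$ such that, for large $N$, every subset of $\{1,\ldots,N\}$ with
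at least $N\exp(-(\log\log N)^c)$ elements contains distinct numbers
$x,x+\psi_1(p-1),\ldots,x+\psi_m(p-1)$ with $p$ prime. No condition is
imposed on the degrees of the polynomials or on the relations between
them. The bound is new even when $p-1$ is replaced by an arbitrary
integer.
\end{abstract}
\maketitle

\section{Introduction}

For positive integers $N$ and $W$, put $[N]=\{1,\ldots,N\}$ and
$$
\Lambda_{1,W}=\{z\geq1:\,Wz+1\text{ is prime}\}.
$$
By theorems of Furstenberg \cite{Fu} and S\'ark\"ozy \cite{Sa}, the
differences of a set of positive upper density include a non-zero
square and a number $p-1$ with $p$ prime. Li and Pan \cite{LP} combined
the two statements.

\begin{Thm}[Li and Pan]\label{LiPan}
Let $\psi\in\Z[x]$ vanish at $0$. Every set of positive integers with
positive upper density contains a pair $x,x+\psi(z)$ with
$z\in\Lambda_{1,W}$.
\end{Thm}

They noted that $CN/\log\log\log N$ elements of $[N]$ are enough, and
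they proved the analogue for relatively dense sets of primes. They also
conjectured that both results hold for any number of polynomials, as in
the theorem of Bergelson and Leibman \cite{BL}. The first conjecture
was proved by Wooley and Ziegler \cite{WZ} (see also \cite{FHK}) and
the second by L\^e and Wolf \cite{LW}. These proofs rely on ergodic
theory and give no bounds.

For a single polynomial, $N^{1-c}$ elements are now known to suffice.
This is due to Green \cite{Gr} in the linear case and to OpenAI
\cite{O1} in higher degree. For several polynomials, Krause, Mousavi,
Tao and Ter\"av\"ainen \cite{KMTT} treat two kinds of families. If the
degrees are distinct, density $(\log N)^{-c}$ suffices. If all the
polynomials are multiples of one polynomial $\psi$, they need density
$(\log\log\log N)^{-c}$ in general, and $\exp(-(\log\log\log N)^c)$ when
$\psi'(0)\neq0$; in the latter case one logarithm is saved for
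three-term patterns.

Even for an unrestricted integer variable, the bounds in the literature
concern special families. For arithmetic progressions, Gowers's bound
\cite{Go1} was improved to density $\exp(-(\log\log N)^c)$ by Leng, Sah
and Sawhney \cite{LSS2}, and then to a quasipolynomial bound in
\cite{O2}. Prendiville \cite{Pr} obtained $(\log\log N)^{-c}$ for
multiples of a monomial, and Altman and Sawhney \cite{AS} obtained
$(\log\log\log N)^{-c}$ for multiples of any one polynomial. Distinct
degrees were handled by Peluse \cite{Pe} and by Shao and Wang
\cite{SW}. See also \cite{BGS}. Here we treat all families.

\begin{Thm}\label{integer}
Let $\psi_1,\ldots,\psi_m\in\Z[x]$ be distinct non-zero polynomials
vanishing at $0$. There is $c>0$ such that, for all sufficiently large
$N$, every $A\subseteq[N]$ with
\begin{equation}\label{bound}
|A|\geq N\exp(-(\log\log N)^c)
\end{equation}
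contains distinct numbers $x,x+\psi_1(z),\ldots,x+\psi_m(z)$ with $z$ a
positive integer.
\end{Thm}

Our main result is that a prime variable costs no further logarithm.

\begin{Thm}\label{prime}
For every $W\geq1$, Theorem \ref{integer} remains true with the
additional requirement $z\in\Lambda_{1,W}$.
\end{Thm}

\begin{Cor}\label{cor}
Let $\psi_1,\ldots,\psi_m$ be distinct non-zero polynomials with
rational coefficients, vanishing at $0$. There is $c>0$ such that, for
all sufficiently large $N$, every $A\subseteq[N]$ satisfying
\eqref{bound} contains distinct numbers
$x,x+\psi_1(p-1),\ldots,x+\psi_m(p-1)$ with $p$ prime.
\end{Cor}
\begin{proof}
Take a common denominator $W$ of the coefficients, apply Theorem
\ref{prime} to the polynomials $\psi_i(Wx)$, and put $p=Wz+1$.
\end{proof}

This is a quantitative form of the first conjecture of Li and Pan in
its full generality. It does not improve the known bounds for one
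polynomial or for distinct degrees, and \eqref{bound} is too weak to
apply to sets of primes. We expect the following, which we cannot
prove.

\begin{Conj}
Corollary \ref{cor} holds with $N\exp(-(\log N)^c)$ on the right of
\eqref{bound}.
\end{Conj}

The usual density increment produces a progression which is too short
to contain a polynomial pattern. We work instead with boxes in a
polynomial ring $\Z[t,u_1,u_2,\ldots]$, where every substitution for
$t$ preserves the pattern. (A related lifting to $\Z^k$ was used by
Lyall and Magyar \cite{LM1}.) The boxes have a large dimension $D$, and
a direct use of the inverse theorem for the Gowers norms would lose a
factor at least exponential in $D$. The main new step, Lemma
\ref{reduce}, avoids this loss. It recovers a dual function of $D$
variables from $D^{O(1)}$ functions of boundedly many variables. The
kernel used there also underlies the spectral approach of \cite{CGS},
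and the recovery is a form of ridge regression. As in \cite{GT1,LSS2},
which follow Heath-Brown and Szemer\'edi, each increment gains a
constant factor. We obtain it from the minimax argument of
\cite{Go2,RTTV}.

Section 2 collects the lemmas, and Sections 3 and 4 prove Theorems
\ref{integer} and \ref{prime}. We put $\psi_0=0$ and
$k=\max\deg\psi_i$. Implied constants and the large constants $C$ may
depend on the $\psi_i$, on $W$, and on the order of the Gowers norm or
dual function in question. A function is \emph{bounded} if it takes
values in $[-1,1]$. We write $\E$ for an average,
$\langle f,g\rangle=\E fg$, and $e(x)=e^{2\pi ix}$. Two distributions
are \emph{$\kappa$-close} if their total variation distance is at most
$\kappa$.

\section{Some Lemmas on Nilsequences and Dual Functions}

For $b:[L]^r\to\R$, extended by zero, the Gowers norm is given by
$$
\|b\|_{U^s[L]^r}^{2^s}=L^{-r(s+1)}\sum_{x,h_1,\ldots,h_s\in\Z^r}\
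\prod_{\omega\in\{0,1\}^s}b(x+\omega\cdot\h).
$$
Suppose that $x_1,\ldots,x_s$ range independently over finite sets, and
that $g_i$ is a bounded function of them which does not depend on
$x_i$. Then $s$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
\Big|\E\,b(x_1+\cdots+x_s)\prod_{i=1}^sg_i\Big|^{2^s}\leq
\E_{x^0,x^1}\prod_{\omega\in\{0,1\}^s}b(x_1^{\omega_1}+\cdots+x_s^{\omega_s}).
\end{equation}

A \emph{nilsequence} on $\Z^D$ is a function $\Theta(g(x)\Gamma)$. Here
$G/\Gamma$ is a filtered nilmanifold with an adapted Mal'cev basis$(X_i)$, $\Theta$ is bounded and Lipschitz, and $g$ is a polynomial
sequence. The \emph{weight} of $X_i$ is the largest $w$ with
$\exp X_i\in G_w$. We need only the following facts from
\cite[Sections 2 and 6]{GT2}. The polynomial sequences form a group.
They are the maps $\prod_i\exp(p_i(x)X_i)$ in which each coordinate
$p_i$ is a real polynomial of degree at most the weight of $X_i$. The
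elements of $\Gamma$ are those with integral coordinates. Left
multiplication by an element with coordinates in $[-\eta,\eta]$ moves
each point of $G/\Gamma$ by at most $\eta$.

\begin{Lem}[Leng, Sah and Sawhney \cite{LSS1}]\label{inverse}
Let $0<\eta<1/2$, and let $b$ be bounded with
$\|b\|_{U^{s+1}[L]}\geq\eta$. Then $\langle b,\chi\rangle\geq1/M$ for a
nilsequence $\chi$ of degree $s$ whose dimension and Lipschitz constant
are at most $M=\exp(\log^C(2/\eta))$.
\end{Lem}

The same holds on $[L]^r$ for fixed $r$, because
$x\mapsto\sum x_i(2L)^{i-1}$ is a Freiman isomorphism onto a subset of
$[(2L)^r]$.

\begin{Lem}\label{schmidt}
Let $L\geq n\geq2$, $\alpha_1,\ldots,\alpha_n\in\R$ and
$e_1,\ldots,e_n\in[n]$. There is a positive integer $q\leq L^{n^C}$
with $\|\alpha_iq^{e_i}\|_{\R/\Z}\leq1/L$ for all $i$. Here $C$ is
absolute.
\end{Lem}

This is Schmidt's recurrence theorem, as developed in the appendices of
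\cite{GT1} and \cite{LM2}. Since we need uniformity in the degrees, a
proof is included in the appendix.

Fix $D\geq1$ and $e_1,\ldots,e_D\in[D]$. For $x\in\Z^D$ write
$$
q*x=(q^{e_1}x_1,\ldots,q^{e_D}x_D).
$$
In Lemmas \ref{flatnil} and \ref{flatdual}, $x$ and $x'$ denote uniform
points of $[L]^D$, independent of each other and of everything else.

\begin{Lem}\label{flatnil}
Let $L\geq n\geq2D$ and $K_0\geq L^{n^C}$. Let $\chi_1,\ldots,\chi_n$ be
nilsequences on $\Z^D$ of degree at most $s$, with dimension and
Lipschitz constant at most $n$. Then there is a random pair
$(a,q)\in\Z^D\times\Z^+$, with $q^DL\leq K_0$, such that $a+q*x$ is
$O(1/L)$-close to uniform on $[K_0]^D$ and
$$
\E|\chi_l(a+q*x)-\chi_l(a+q*x')|\ll1/L\qquad(1\leq l\leq n).
$$
\end{Lem}
\begin{proof}
We adapt the iteration of \cite{LSS2}. There is one stage for each pair
$(w,d)$, taken in the order $w=1,\ldots,s$ and, for each $w$,
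$d=w,\ldots,1$. Let $S$ be the number of stages. Choose integers
$K_1,\ldots,K_S$ with $K_S=L$ and $K_{i-1}\geq K_i^{n^{C'}}$, where
$C'$ is large.

Suppose that, on entering the $i$th stage $(w,d)$, each of our $n$
polynomial sequences $g$ has constant coordinates in the weights below
$w$, and coordinates of degree at most $d$ in weight $w$. The latter
contain at most $n^2D^s$ terms $\alpha x_1^{j_1}\cdots x_D^{j_D}$ of
degree $d$ altogether. Lemma \ref{schmidt} gives
$q_i\leq K_i^{n^{O(1)}}$ such that, for all these terms,
$$
\|\alpha q_i^{e_1j_1+\cdots+e_Dj_D}\|_{\R/\Z}\leq K_i^{-2s-2}.
$$
Choose $a_i$ uniformly in $[K_{i-1}]^D$. In each coordinate of weight
$w$ of $g(a_i+q_i*y)$, the part of degree $d$ is the sum of a
polynomial with integral coefficients and a polynomial of size at most
$K_i^{-2}$ on $[K_i]^D$. Let $\gamma$ and $\epsilon$ be the polynomial
sequences having these two summands, respectively, as coordinates of
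weight $w$, and all other coordinates zero. Replace $g$ by
$$
g'(y)=\epsilon(y)^{-1}g(a_i+q_i*y)\gamma(y)^{-1}.
$$
As $G_w/G_{w+1}$ is central in $G/G_{w+1}$, the coordinates of $g'$ are
constant in weights below $w$ and have degree less than $d$ in weight
$w$. For $y\in[K_i]^D$,
$$
|\Theta(g(a_i+q_i*y)\Gamma)-\Theta(g'(y)\Gamma)|\leq nK_i^{-2}\leq1/L.
$$
Also $a_i+q_i*y$ is $1/L$-close to uniform on $[K_{i-1}]^D$, since
$Dq_i^DK_i\leq K_{i-1}/L$.

After the last stage all the sequences are constant. The composition of
the $S$ maps $y\mapsto a_i+q_i*y$ has the form $x\mapsto a+q*x$ with
$q=q_1\cdots q_S$, and the errors of the $S$ stages add.
\end{proof}

Now let $Z$ be a finite abelian group with a homomorphism $\Z^D\to Z$,
which we omit from the notation, and let $K$ be a positive integer. For
$r\geq1$, let $\D_r$ be the set of \emph{dual functions}
$$
F(z)=\E_\theta\,\E_{y_1,\ldots,y_r\in[K]^D}
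\prod_{\omega\in\{0,1\}^r\setminus\{0\}}f_{\theta,\omega}(z+\omega\cdot\y)
\qquad(z\in Z),
$$
where the $f_{\theta,\omega}$ are bounded and $\theta$ runs over a
finite probability space. This set is compact and convex, and it
contains $1$. We always fix a representation of $F$. For $r\geq2$ and
$a\in\Z^D$, let $F_a\in\D_{r-1}$ be the dual function built from
$$
z\mapsto f_{\theta,(\omega,0)}(z)f_{\theta,(\omega,0)}(z+a),
\qquad\omega\in\{0,1\}^{r-1}\setminus\{0\}.
$$
Iterating, we define $F_{a_1,\ldots,a_l}\in\D_{r-l}$ for $0\leq l<r$.

Let ${\bf e}_1,\ldots,{\bf e}_D$ be the standard basis of $\Z^D$. A
\emph{probe} is a tuple $\rho=(b;a_1,\ldots,a_l)$, where $0\leq l<r$,
$b\in\Z^D$, and each $a_i$ is a map of the form $x\mapsto h$ or
$x\mapsto h+x_j{\bf e}_j$ with $h\in\Z^D$. We put
$$
\rho F(z,x)=F_{a_1(x),\ldots,a_l(x)}(z+b).
$$
This depends on fewer than $r$ coordinates of $x$.

\begin{Lem}\label{reduce}
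Let $r,K_0\geq1$ and $0<\kappa<1/2$. There are an integer
$n\leq(D/\kappa)^{O_r(1)}$, a random list of probes
$\rho_1,\ldots,\rho_n$, and a bounded function $\Phi$ on $\R^n$ which
is $n$-Lipschitz for the $\ell^1$ norm, with the following property. If
$K\geq nK_0$, then for every $F\in\D_r$ and every
$x\in\{0,\ldots,K_0\}^D$,
$$
\E_\rho\,\E_{z\in Z}\big|F(z+x)-\Phi(\rho_1F(z,x),\ldots,\rho_nF(z,x))\big|\leq\kappa.
$$
\end{Lem}
\begin{proof}
Unused probes may be added, so it is enough to bound separately the
number of probes, the Lipschitz constant and the required ratio
$K/K_0$. We use induction on $r$. For $r=1$ we have
$|F(z+x)-F(z)|\leq2DK_0/K$, and $F(z)$ is the value of a probe.

Let $r\geq2$. In the Hilbert space $\mathcal H$ of functions of
$(\theta,y_1,\ldots,y_{r-1})$, with the mean square norm, define
\begin{align*}
v_z&=\prod_{\omega\in\{0,1\}^{r-1}\setminus\{0\}}f_{\theta,(\omega,0)}(z+\omega\cdot\y),\\
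w_z&=\E_{y_r\in[K]^D}\prod_{\omega\in\{0,1\}^{r-1}}f_{\theta,(\omega,1)}(z+y_r+\omega\cdot\y).
\end{align*}
These vectors have norm at most $1$, and
\begin{equation}\label{gram}
F(z)=\langle v_z,w_z\rangle,\quad F_a(z)=\langle v_z,v_{z+a}\rangle,\quad
\|w_{z+h}-w_z\|\leq\frac{2D|h|_\infty}K.
\end{equation}
Put $\lambda=(\kappa/8D)^2$ and $M=\lceil(32D/\kappa\lambda)^2\rceil$.
Choose $h_1,\ldots,h_M$ independently and uniformly in $[MK_0]^D$. Fix
$z$ for the moment. For $0\leq j\leq D$ let
$x^{(j)}=(x_1,\ldots,x_j,0,\ldots,0)$, and define
$V_j:\mathcal H\to\R^M$ and $S_j$ by
$$
V_jw=M^{-1/2}\big(\langle v_{z+x^{(j)}+h_i},w\rangle\big)_{i\leq M},
\qquad S_j=V_j^*V_j.
$$
The operator $S_j$ is the average of $M$ independent, identically
distributed operators of Hilbert--Schmidt norm at most $1$. Hence
$\E\|S_j-\E S_j\|\leq M^{-1/2}$. Also $\|\E S_j-\E S_{j-1}\|\leq2/M$,
because $h_i+x_j{\bf e}_j$ is $1/M$-close to $h_i$. So, outside an
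event of probability at most $4DM^{-1/2}/\lambda\leq\kappa/8$, we have
\begin{equation}\label{good}
\|S_j-S_{j-1}\|\leq\lambda\qquad(1\leq j\leq D).
\end{equation}

Assume \eqref{good}, and put $Q_j=(S_{j-1}+\lambda)^{-1/2}$. Both $S_j$
and $S_{j-1}$ are at most $S_{j-1}+\lambda$ as quadratic forms, so
$V_jQ_j$ and $V_{j-1}Q_j$ are contractions. Therefore the $M\times M$
matrix
$$
T_j=V_jV_{j-1}^*(V_{j-1}V_{j-1}^*+\lambda)^{-1}=V_jQ_j^2V_{j-1}^*
$$
is a contraction. Moreover $V_j-T_jV_{j-1}=\lambda V_jQ_j^2$ has norm
at most $\sqrt\lambda$. By telescoping,
$$
\|V_D-T_D\cdots T_1V_0\|\leq D\sqrt\lambda=\kappa/8.
$$
Let $g_j=(F(z+x^{(j)}+h_i))_{i\leq M}$. If $K\geq64DMK_0/\kappa$, then
\eqref{gram} gives $\|M^{-1/2}g_j-V_jw_z\|\leq\kappa/16$. Thus
\begin{equation}\label{chain}
M^{-1/2}\|g_D-T_D\cdots T_1g_0\|\leq\kappa/4.
\end{equation}

By \eqref{gram}, the entries of $MV_{j-1}V_{j-1}^*$ and $MV_jV_{j-1}^*$
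are the numbers
\begin{equation}\label{entries}
F_a(z+h_i+x^{(j-1)}),\qquad a=h_{i'}-h_i\ \text{ or }\ a=h_{i'}-h_i+x_j{\bf e}_j.
\end{equation}
Regard the first coordinate of $T_D\cdots T_1g_0$ as a function of
$g_0$ and of these entries. Restrict it to the data in $[-1,1]$ for
which the matrices standing for $V_{j-1}V_{j-1}^*$ are positive
semidefinite and the $T_j$ are contractions. By the resolvent identity
and telescoping, it is $O(\lambda^{-2})$-Lipschitz there. Truncate it
to $[-1,1]$ and extend it to a bounded function $\Phi_0$ of arbitrary
data, with the same Lipschitz constant. Permuting the $h_i$ preserves
\eqref{good} and permutes the coordinates in \eqref{chain}. Hence
$$
\E|F(z+h_1+x)-\Phi_0|\leq\kappa/4+2\cdot\kappa/8=\kappa/2.
$$

Now let $z$ be uniform, and condition on the $h_i$. For each number in
\eqref{entries}, apply the induction hypothesis to $F_a$, the point
$x^{(j-1)}$ and the uniform base point $z+h_i$, with accuracy
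$(\kappa/D)^C$. Substituting these approximations in $\Phi_0$ costs at
most $\kappa/2$ in mean. The value at $(z+h_i,x^{(j-1)})$ of a probe
applied to $F_a$ is the value at $(z+h_1,x)$ of a probe applied to $F$.
The same is true of each coordinate of $g_0$. These new probes do not
depend on $F$, $z$ or $x$. Since $z+h_1$ is uniform and independent of
them, the induction is complete.
\end{proof}

\begin{Lem}\label{probe}
Let $F\in\D_s$, $z\in Z$, $0<\eta<1/2$ and $K\geq CDK_0/\eta$, and let
$\rho$ be a probe. There are $M\leq\exp(\log^C(2/\eta))$ and
nilsequences $\chi_1,\ldots,\chi_M$ of degree less than $2^s$, with
dimension and Lipschitz constant at most $M$, such that
$$
\E_{x\in[K_0]^D}|\rho F(z,x)-\chi_1(x)-\cdots-\chi_M(x)|\leq\eta.
$$
\end{Lem}
\begin{proof}
The argument is a finite form of that of Frantzikinakis \cite{Fr}.
Regard $\Psi(x)=\rho F(z,x)$ as a function on $\Z^r$, where
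$1\leq r\leq s$. It is an average of functions
$$
\E_{\y}\prod_{i=1}^{2^s}g_i(\omega_i\cdot\y+\ell_i(x)).
$$
Here the $g_i$ are bounded (some equal to $1$), $\omega_i\neq0$, and
$\ell_i:\Z^r\to\Z^D$ is linear with $|\ell_i(x)|_\infty\leq s|x|_\infty$.

Let $b$ be bounded and supported on $[K_0]^r$. In
$\langle b,\Psi\rangle$ write $x=x^1+\cdots+x^{2^s}$, where $x^i$ runs
over $[K_0]^r$ for $i\geq2$ and $x^1$ runs over a box of side $O(K_0)$.
For each $i$, subtract $\ell_i(x^i)$ from one of the variables
occurring in $\omega_i\cdot\y$. This costs $O(DK_0/K)$, and afterwards
the $i$th factor does not depend on $x^i$. Fix $\y$ and apply
\eqref{box} in $(\Z/CK_0\Z)^r$, absorbing the restriction on each $x^i$
into a factor with another index. We obtain
\begin{equation}\label{anti}
|\langle b,\Psi\rangle|\ll\|b\|_{U^{2^s}[K_0]^r}+DK_0/K.
\end{equation}

By \eqref{anti} and Lemma \ref{inverse}, there is
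$M_0\leq\exp(\log^{O(1)}(2/\eta))$ such that
$\langle b,\Psi\rangle>\eta/3$ implies $\langle b,\chi\rangle\geq1/M_0$
for some $\chi\in\mathcal X$. Here $\mathcal X$ is the set of
nilsequences of degree less than $2^s$ with dimension and Lipschitz
constant at most $M_0$. So every bounded $b$ satisfies
$$
\langle b,\Psi\rangle-M_0\sup_{\chi\in\mathcal X}\langle b,\chi\rangle\leq\eta/3.
$$
By duality, the $L^1$ distance from $\Psi$ to the convex hull of
$M_0\mathcal X$ is at most $\eta/3$. By random sampling, each element
of this hull is within $\eta/3$ of an average of
$M=\lceil(3M_0/\eta)^2\rceil$ elements of $M_0\mathcal X$.
\end{proof}

\begin{Lem}\label{flatdual}
Let $0<\kappa<1/2$, $L\geq E\geq\exp(\log^C(2D/\kappa))$ and
$K\geq L^E$. For every $F\in\D_s$ there is a random pair
$(a,q)\in Z\times\Z^+$, with $q^DL\leq K$, such that $a+q*x$ is
$O(\kappa)$-close to uniform on $Z$ and
$$
\E|F(a+q*x)-F(a+q*x')|\ll\kappa.
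$$
\end{Lem}
\begin{proof}
Put $K_0=\lfloor\sqrt K\rfloor$. In Lemma \ref{reduce}, average over
the point of $[K_0]^D$ and fix a list of $n$ probes for which the mean
error is at most $\kappa$. For each $z$, approximate each probe by
Lemma \ref{probe} with $\eta=\kappa/n^2$, and substitute in $\Phi$. We
get bounded functions $\Phi_z$ on $\Z^D$ with
$$
\E_{z\in Z}\E_{y\in[K_0]^D}|F(z+y)-\Phi_z(y)|\leq2\kappa.
$$
Each $\Phi_z$ is an $n$-Lipschitz function of at most $nM$
nilsequences, where $M\leq\exp(\log^{O(1)}(2D/\kappa))$. Choose $z$
uniformly, and then choose $(a',q)$ by Lemma \ref{flatnil} for these
nilsequences. The point $a'+q*x$ is $O(1/L)$-close to uniform on
$[K_0]^D$, and
$$
\E|\Phi_z(a'+q*x)-\Phi_z(a'+q*x')|\ll n^2M/L\leq\kappa.
$$
Hence $a=z+a'$ and $q$ have the required properties.
\end{proof}

The last lemma comes from Bergelson's PET induction \cite{Be}; part (i)
is essentially in \cite{FHK}. It is proved in the appendix.

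\begin{Lem}\label{pet}
There are integers $r\geq1$ and $s,s_1\geq2$, and a finite set $\cC$ of
non-zero polynomials in $\Z[h_1,\ldots,h_r]$, depending only on the
$\psi_i$, with the following properties. Let $\cR$ be a commutative
ring with an additive homomorphism to a finite abelian group $Z$. Let
$f_0,\ldots,f_m$ be bounded functions on $Z$.

{\rm(i)} For all $y,t\in\cR$ and $b:[J]\to\R$,
$$
\Big|\E_{x\in Z}\E_{n\in[J]}\,b(n)\prod_{i=0}^mf_i(x+\psi_i(y+tn))\Big|\ll\|b\|_{U^{s_1}[J]}.
$$

{\rm(ii)} Let $\cR$ be a polynomial ring over $\Z[t]$. For an integer
$H\geq1$, let $\cC_H$ be the set of non-zero polynomials
$c(t\h)\in\Z[t]$ with $c\in\cC$, $\h\in\Z^r$ and $|\h|_\infty\leq H$.
Let $\iota:\Z^D\to\cR$ be an additive map whose values are divisible by
every member of $\cC_H$, and use it to define $\D_s$. Let $y$ be
uniform on a finite set $Y\subseteq\cR$. Suppose that $y+th$ and
$y+\iota(z)/c$ are $1/H$-close to $y$ for all $|h|\leq H$, $z\in[K]^D$
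and $c\in\cC_H$. Then, for $0\leq j\leq m$,
$$
\Big|\E_{x\in Z}\E_{y\in Y}\prod_{i=0}^mf_i(x+\psi_i(y))\Big|^{2^{r+s}}
\leq\max_{F\in\D_s}\langle f_j,F\rangle+O(1/H).
$$
\end{Lem}

\section{Proof of Theorem \ref{integer}}

Let $\delta>0$ be sufficiently small. Call a quantity \emph{moderate}
if it is at most $\exp(\log^{O(1)}(1/\delta))$. Put
$$
c_0=\frac1{8(m+1)},\qquad T=\lceil2c_0^{-1}\log(1/\delta)\rceil,\qquad
H=\lceil\delta^{-C}\rceil,
$$
so that $(1+c_0)^T\delta>1$. Note that the $T$th power of a moderate
quantity is moderate.

Let $\cR=\Z[t,u_1,\ldots,u_T]$. For $x\in\cR$, let $\|x\|_1$ be the sum
of the absolute values of its coefficients. For $\tau\in\Z[t]$, let
$x^\tau$ be the result of substituting $\tau$ for $t$. The map
$x\mapsto x^\tau$ is a ring homomorphism. Define
$$
\sigma=\pm t\prod_{c\in\cC_H}c\in\Z[t],
$$
with the sign making the leading coefficient positive. There is an
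integer $R$, with $H\leq R\leq H^{O(1)}$, such that $k\deg\sigma\leq R$
and $\|\sigma\|_1,\|\sigma/c\|_1\leq2^R$ for all $c\in\cC_H$.

Let $\cM_j$ be the set of monomials in $t,u_1,\ldots,u_j$ which are
divisible by $t$ and have all exponents at most $R^j$. Let $\cN_j$ be
the set of monomials in $t,u_1,\ldots,u_{j-1}$ which are divisible by
$t$ and have all exponents at most $R^j/k$. The number
$|\cM_T|\leq(R^T+1)^{T+1}$ is moderate. Choose a moderate integer
$E\geq|\cM_T|\geq R^T$ which is admissible in Lemma \ref{flatdual} for
$\kappa=1/H$ and all $D\leq|\cM_T|$. Put
$$
L_0=2^E,\qquad K_j=L_{j-1}^E,\qquad L_j=K_j^{4k}\qquad(1\leq j\leq T).
$$
Then $\log L_T$ is moderate. On the other hand $E\geq1/\delta$, so
every moderate quantity is $L_0^{o(1)}$ as $\delta\to0$. We call errors
of size $O(L_0^{-1/2})$ \emph{negligible}. Define
$$
X_j=\Big\{\sum_{\mu\in\cM_j}x_\mu\mu:\,x_\mu\in[L_j]\Big\},\qquad
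Y_j=\Big\{tu_j+\sum_{\mu\in\cN_j}y_\mu\mu:\,y_\mu\in[K_j^2]\Big\},
$$
and, for $f:\cR\to[0,1]$,
$$
I_j(f)=\E_{x\in X_j}\E_{y\in Y_j}\prod_{i=0}^mf(x+\psi_i(y)).
$$
The variables $u_j$ are needed only in Section 4. Both of our theorems
will be deduced from the following one.

\begin{Thm}\label{ring}
There are a moderate integer $P$ and a set $\cS$ of at most $e^P$
triples $(j,a,\tau)\in[T]\times\cR\times t\Z[t]$ with the following
properties. Each $\tau$ has positive leading coefficient,
$\deg\tau\leq P$ and $\|\tau\|_1\leq e^P$. For every $f:\cR\to[0,1]$
with $\E_{x\in X_T}f(x)\geq\delta$, there is $(j,a,\tau)\in\cS$ such
that the function $f'(x)=f(a+x^\tau)$ satisfies
$I_j(f')\geq\delta^{m+1}/2$.
\end{Thm}
\begin{proof}
Let $1\leq j\leq T$, and let $f:\cR\to[0,1]$ have mean
$\alpha\geq\delta$ on $X_j$. Put $\beta=(1+c_0)\alpha$, and suppose that
\begin{equation}\label{noinc}
\E_{x\in X_{j-1}}f(a+x^{q\sigma})\leq\beta\qquad\text{for all }a\in X_j,\ q\in[K_j].
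\end{equation}
We shall show that $I_j(f)\geq\alpha^{m+1}/2$.

Identify $X_j$ with $Z=(\Z/L_j\Z)^{\cM_j}$, and let $\bar f$ be the
function on $Z$ corresponding to $f|_{X_j}$. Map $\cR$ to $Z$ by
reducing the coefficients and discarding the monomials outside $\cM_j$.
For $y\in Y_j$, the polynomial $\psi_i(y)$ involves only monomials of
$\cM_j$, since $\psi_i(0)=0$. Also $\|\psi_i(y)\|_1\leq K_j^{3k}$. So
$x+\psi_i(y)\in X_j$ for all but a negligible proportion of $x\in X_j$,
and $I_j(f)$ differs negligibly from $\bar I(\bar f)$, where
$$
\bar I(g)=\E_{x\in Z}\E_{y\in Y_j}\prod_{i=0}^mg(x+\psi_i(y)).
$$

Let $D=|\cM_{j-1}|$, $K=K_j$, $L=L_{j-1}$ and $\kappa=1/H$. Identify
$\Z^D$ with the span of $\cM_{j-1}$, so that $[L]^D=X_{j-1}$. Put
$\iota(x)=x^\sigma$, and let $e_\mu\leq D$ be the exponent of $t$ in
$\mu$. Then
$$
\iota(q*x)=x^{q\sigma}.
$$
If $|z|_\infty\leq K$ and $c\in\cC_H$, then $\iota(z)$ and $\iota(z)/c$
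involve only monomials of $\cN_j$, and their norms are at most
$DK2^{R^T}\leq K^{3/2}$. The box $Y_j$ has side $K^2$, so the
hypotheses of Lemma \ref{pet}(ii) hold with $Y=Y_j$.

Take $F\in\D_s$, put $F_+=\max(F,0)$, and let $(a,q)$ be given by Lemma
\ref{flatdual}. Then
$$
\langle\bar f,F\rangle\leq\langle\bar f,F_+\rangle
=\E\,\bar f(a+q*x)F_+(a+q*x')+O(\kappa).
$$
Regard $a$ as an element of $X_j$. We have
$\bar f(a+q*x)=f(a+x^{q\sigma})$ unless some coordinate of $a+q*x$ is
within $K^{3/2}$ of $0$ modulo $L_j$, and this has probability
$O(\kappa)$. Averaging first over $x$ and using \eqref{noinc}, we get
$$
\langle\bar f,F\rangle\leq\beta\,\E_{z\in Z}F_+(z)+O(\kappa).
$$
By the minimax theorem,
$$
\min_{g:Z\to[0,\beta]}\max_{F\in\D_s}\langle\bar f-g,F\rangle
=\max_{F\in\D_s}\big(\langle\bar f,F\rangle-\beta\,\E F_+\big)\ll\kappa.
$$
Let $g$ attain the minimum. Replacing $\bar f$ by $g$ one factor at a
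time, Lemma \ref{pet}(ii) gives
$$
|\bar I(\bar f)-\bar I(g)|\ll H^{-1/2^{r+s}}\leq\delta^{m+2}.
$$
Taking $F=1$, we see that $\E g\geq\alpha-O(\kappa)$, so that
$\E(1-g/\beta)\leq2c_0$. Since $\prod_i\xi_i\geq1-\sum_i(1-\xi_i)$ for
$\xi_i\in[0,1]$, it follows that
$$
\bar I(g)\geq\beta^{m+1}(1-2(m+1)c_0)\geq\tfrac34\alpha^{m+1}.
$$
Hence $I_j(f)\geq\alpha^{m+1}/2$, as claimed.

Now start with $f_T=f$. Whenever \eqref{noinc} fails for $f_j$, say at
$(a_j,q_j)$, put $f_{j-1}(x)=f_j(a_j+x^{q_j\sigma})$. The mean grows by
a factor of at least $1+c_0$ at each step. So the process stops at some
$j\geq1$, and then $I_j(f_j)\geq\delta^{m+1}/2$. We have
$f_j(x)=f(a+x^{\tau_j})$ for some $a$, where $\tau_T=t$ and
$\tau_{i-1}=q_i\sigma(\tau_i)$. Thus $\deg\tau_j\leq R^T$ and
$$
\log\|\tau_{i-1}\|_1\leq\log K_T+R+R\log\|\tau_i\|_1,
$$
so $\log\|\tau_j\|_1$ is moderate. At most $T(|X_T|K_T)^T$ triples
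$(j,a,\tau_j)$ can arise, and the logarithm of this number is moderate.
\end{proof}

Suppose now that $A$ satisfies \eqref{bound}, and put
$\delta=\frac14\exp(-(\log\log N)^c)$. We take $c$ so small that each
of the moderate bounds in this section and the next is
$(\log N)^{o(1)}$. Regard $A$ as a subset of $\Z/2N\Z$, where it has
density at least $2\delta$. Given integral values $t_0,u_1,\ldots,u_T$
of the variables, define
\begin{equation}\label{fn}
f_n(x)=\1_A(n+x(t_0,u_1,\ldots,u_T))\qquad(n\in\Z/2N\Z,\ x\in\cR).
\end{equation}
By averaging, $f_n$ has mean at least $\delta$ on $X_T$ for a
proportion at least $\delta$ of all $n$.

Take $t_0=3^P$ and $u_1=\cdots=u_T=1$, and apply Theorem \ref{ring} to
one such $f_n$. We find $x,x+\psi_1(z),\ldots,x+\psi_m(z)$ in $A$
modulo $2N$, where $z$ is the value of some $y^\tau$ with $y\in Y_j$.
Now $\tau(t_0)$ is a positive multiple of $t_0$, so $z\geq t_0$, and
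the $\psi_i(z)$ are distinct if $P$ is taken large. Also $\log z$ is
moderate, so $|\psi_i(z)|<N$ and the pattern lies in $A$ as a set of
integers. This proves Theorem \ref{integer}.\qed

\section{Proof of Theorem \ref{prime}}

We keep the notation of Section 3, and let $s_1$ be as in Lemma
\ref{pet}(i). Enlarging $P$, we may assume that $P\geq\delta^{-m-2}$,
$P\geq(T+1)R^T$ and $|Y_j|\leq e^P$ for all $j$. Put
$$
J=P^{2^{s_1+5}},\qquad t_0=(J^2)!,\qquad Q_0=e^{P^2},
$$
$$
U_0=\lceil\exp((\log N)^{9/10})\rceil,\qquad U_j=U_{j-1}^{2P}\quad(1\leq j\leq T).
$$
Then $J$, $\log t_0$ and $\log Q_0$ are moderate, and $U_T=N^{o(1)}$.
Define
$$
\nu_{q,Q}(n)=\prod_{p\leq Q,\ p\nmid q}\frac{\1_{p\nmid qn+1}}{1-1/p},
$$
where $p$ runs over primes.

Removing all the primes up to $Q_0$ by a congruence condition would
cost a logarithm in \eqref{bound}. We remove only those up to $J^2$.
The others are handled by the next lemma, in which the sieve is
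compared with a random one, in the spirit of \cite{BFT}.

\begin{Lem}\label{sieve}
Let $t_0\mid q$, and let $u$ be uniform on an interval of at least
$U_0$ integers. Put $b(h)=\nu_{q,Q_0}(u+h)-1$. Then
$\|b\|_{U^{s_1}[J]}\leq P^{-8}$ outside an event of probability
$O(\exp(-J^{1/4}))$.
\end{Lem}
\begin{proof}
Let $p$ run over the primes with $p\leq Q_0$ and $p\nmid q$. They all
exceed $J^2$, and $\sum1/p\ll\log P$. Say that $p$ \emph{removes}
$h\in[J]$ if $p\mid q(u+h)+1$. For $B\subseteq[J]$, apply the
Bonferroni inequalities with $J^2$ terms. The probability that no
element of $B$ is removed equals
$$
\prod_p\Big(1-\frac{|B|}p\Big)
+O\bigg(\frac{(J\sum1/p)^{J^2}}{(J^2)!}+\frac{(JQ_0)^{J^2}}{U_0}\bigg),
$$
and the error is $O(e^{-J^2})$. By inclusion and exclusion, the set of
removed elements is $O(4^Je^{-J^2})$-close to that in the following
\emph{first model}. The primes act independently, and $p$ removes at
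most one element, each with probability $1/p$.

In the \emph{second model}, $p$ removes $h$ with probability $1/p$,
independently for all pairs $(p,h)$. Consider, for one prime $p$, the
density of the first model with respect to the second. It equals
$(1-J/p)(1-1/p)^{-J}\leq1$ when nothing is removed,
$(1-1/p)^{1-J}\leq1+2J/p$ when one element is removed, and $0$
otherwise. So its second moment is at most $1+2J^2/p^2$, and the
product of these moments is $O(1)$. By the Cauchy--Schwarz inequality,
an event of probability $\eta$ in the second model has probability
$O(\sqrt\eta)$ in the first.

In the second model the $b(h)$ are independent, have mean zero, and are
$O(P^2)$. Only degenerate cubes contribute to the mean of
$\|b\|_{U^{s_1}[J]}^{2^{s_1}}$, which is therefore
$O(P^{2^{s_1+1}}/J)=O(J^{-15/16})$. Changing one $b(h)$ alters this
quantity by $O(J^{-15/16})$. By the bounded differences inequality, it
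exceeds $J^{-1/4}=(P^{-8})^{2^{s_1}}$ with probability at most
$\exp(-J^{3/8}/C)$. The lemma follows.
\end{proof}

\begin{Lem}\label{model}
There is $c_2>0$ with the following property. For large $N$ there are
$Q$, $\varepsilon$ and a function $\Lambda^*$ such that
$$
\exp((\log N)^{c_2})\leq1/\varepsilon\leq Q\leq\exp(2(\log N)^{1/20})
$$
and, whenever $q\leq Q$ and $U_0\leq U\leq\sqrt N$,
\begin{gather*}
\Lambda^*(qn+1)\geq\varepsilon^{1/2}\nu_{q,Q}(n)\qquad(n\geq1),\\
\|(\Lambda-\Lambda^*)(q\,\cdot+1)\|_{U^{s_1}[U]}\ll q\varepsilon.
\end{gather*}
Here $\Lambda$ is the von Mangoldt function.
\end{Lem}
\begin{proof}
Call a real zero $\beta\geq1-1/(1000\log Q)$ of $L(\cdot,\chi)$
\emph{exceptional at level $Q$} if $\chi$ is a primitive real character
of conductor at most $Q$. There is at most one such zero. Following
\cite{TT}, put
$$
\Lambda^*(n)=(1-\chi(n)n^{\beta-1})\prod_{p\leq Q}\frac{\1_{p\nmid n}}{1-1/p},
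$$
omitting the first factor if there is none. We use the following
theorem of Leng \cite{Le}, in the form of \cite[Proposition 4.6]{MTW}
and \cite[Lemma 3.1]{KMTT}. There is $0<c_1<1$, depending on $s_1$,
such that
$$
\|\Lambda-\Lambda^*\|_{U^{s_1}[X]}\ll\varepsilon:=\exp(-(\log Q)^{c_1})
$$
whenever $(\log\log X)^{1/c_1}\leq\log Q\leq(\log X)^{1/10}$. Take
$X=qU+1$. Restriction to a progression of difference $q$ increases the
normalized norm by a factor $O(q)$; see \cite[Section 2]{KMTT}.

It remains to choose $Q$. Let $Q_1=\lceil\exp((\log N)^{c_1/40})\rceil$
and $Q_2=\lceil\exp((\log N)^{1/20})\rceil$. If no zero with
$1-\beta\leq1/\log N$ is exceptional at level $Q_1$, take $Q=Q_1$.
Otherwise that zero is also the exceptional one at level $Q_2$, and the
class number formula gives $1-\beta\gg1/Q_1$. In this case take
$Q=Q_2$. In both cases the first factor of $\Lambda^*(n)$, if present,
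is at least $1-2^{\beta-1}\geq\varepsilon^{1/2}$ for $n\geq2$.
\end{proof}

Choose $u_j$ uniformly in $[U_j]$, independently for $1\leq j\leq T$.
For a triple $(j,a,\tau)\in\cS$, put $d=\tau(t_0)$ and $q=Wd$. Then $d$
is a positive multiple of $t_0$, and $\log q$ is moderate. For
$y\in Y_j$ and $h\in\Z$, the value of $(y+th)^\tau$ at
$(t_0,u_1,\ldots,u_T)$ has the form
$$
d(u_j+v+h),
$$
where $v$ depends only on $d$, $y$ and $u_1,\ldots,u_{j-1}$, and
$0<v\leq U_j-J$. There are at most $e^{2P}$ choices for the triple and
$y$. So, by Lemma \ref{sieve}, with probability at least $1/2$ we have
\begin{equation}\label{window}
\|\nu_{q,Q_0}(u_j+v+\cdot)-1\|_{U^{s_1}[J]}\leq P^{-8}
\end{equation}
for all these choices simultaneously.

Assume \eqref{window}, and take $n$ such that the function $f_n$ of
\eqref{fn} has mean at least $\delta$ on $X_T$. Let $(j,a,\tau)$ and
$f'$ be given by Theorem \ref{ring}. In $I_j(f')$ we may replace $y$ by
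$y+th$ and average over $h\in[J]$, with negligible error. Pass to
$(\Z/L_j\Z)^{\cM_j}$ as in Section 3, and apply Lemma \ref{pet}(i) and
\eqref{window} for each $y$. This gives
$$
\E_{x\in X_j}\E_{y\in Y_j}\E_{h\in[J]}\,\nu_{q,Q_0}(u_j+v+h)
\prod_{i=0}^mf'(x+\psi_i(y+th))\geq\frac{\delta^{m+1}}4.
$$
The left side is non-negative for every triple, every $n$ and all
$u_1,\ldots,u_T$. Sum it over $\cS$, and average over $n$ and the
$u_i$. Writing
$$
r_A(z)=\E_{n\in\Z/2N\Z}\prod_{i=0}^m\1_A(n+\psi_i(z)),
$$
we obtain
$$
\sum_{(j,a,\tau)\in\cS}\E_{u,y,h}\,\nu_{q,Q_0}(u_j+v+h)\,r_A(d(u_j+v+h))
\geq\frac{\delta^{m+2}}8.
$$
The variable $u_j+v+h$ lies in $[2U_j]$ and takes each value with
probability at most $1/U_j$. Hence for some triple, with $U=2U_j$,
\begin{equation}\label{rough}
\E_{n\in[U]}\,\nu_{q,Q_0}(n)r_A(dn)\geq e^{-2P}.
\end{equation}

Let $Q$, $\varepsilon$ and $\Lambda^*$ be as in Lemma \ref{model}, and
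note that $q,Q_0\leq Q$. We claim that
\begin{equation}\label{cramer}
\|\nu_{q,Q}-\nu_{q,Q_0}\|_{U^{s_1}[U]}^{2^{s_1}}\ll1/Q_0.
\end{equation}
Expand the left side as an alternating sum over the sets
$B\subseteq\{0,1\}^{s_1}$ of vertices carrying $\nu_{q,Q}$. We have
$\log U/\log Q\geq(\log N)^{4/5}$, so the fundamental lemma of the
sieve applies (cf.\ \cite[Proposition 5.2]{TT}). It evaluates the term
of $B$ as
$$
\|1\|_{U^{s_1}[U]}^{2^{s_1}}\prod_{p\leq Q_0}\beta_p\prod_{Q_0<p\leq Q}\beta_{p,B}
+O(e^{-\sqrt{\log N}}),
$$
where the local factors $\beta_p$ do not depend on $B$. A local factor
equals $1$ if $p\mid q$. Otherwise it is $1+O(p^{-2})$, because the
forms $x+\omega\cdot\h$ are pairwise independent modulo $p$. The main
terms therefore cancel up to $O(1/Q_0)$, which proves \eqref{cramer}.

Lemma \ref{pet}(i), with $\cR=\Z$ and $t=d$, shows that
$$
|\E_{n\in[U]}\,b(n)r_A(dn)|\ll\|b\|_{U^{s_1}[U]}
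$$
for every $b$. By \eqref{rough} and \eqref{cramer},
$\E_{n\in[U]}\nu_{q,Q}(n)r_A(dn)\geq e^{-2P}/2$. Lemma \ref{model} now
gives
$$
\E_{n\in[U]}\,\Lambda(qn+1)r_A(dn)\geq\tfrac12\varepsilon^{1/2}e^{-2P}-O(q\varepsilon)\geq\varepsilon,
$$
since $P$ and $\log q$ are $(\log N)^{o(1)}$. The proper prime powers,
and the $O(1)$ values of $n$ for which the $\psi_i(dn)$ are not
distinct, contribute $O(U^{-1/3})=o(\varepsilon)$. So there is $z=dn$
such that $Wz+1=qn+1$ is prime, the $\psi_i(z)$ are distinct, and
$r_A(z)>0$. As $|\psi_i(z)|=N^{o(1)}$, the resulting pattern modulo
$2N$ is a pattern in the integers. This proves Theorem
\ref{prime}.\qed

\section*{Appendix: Polynomial Recurrence and the PET Induction}

\begin{proof}[Proof of Lemma \ref{schmidt}]
We may assume that $n$ is large and $L$ is an integer. We use
Vinogradov's estimates for $S=\E_{x\in[X]}e(\sum_{l=1}^n\gamma_lx^l)$,
which are given with explicit constants in \cite[Chapter 3]{ACK}. There
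are $C_n$ and $\rho_n>0$, with $\log C_n\leq n^{O(1)}$ and
$1/\rho_n\leq n^{O(1)}$, for which the following holds. Either
$|S|\leq C_nX^{-\rho_n}$, or there are integers $q\geq1$ and $a_l$ with
$$
|S|\leq C_n\Big(q+\max_lX^l|q\gamma_l-a_l|\Big)^{-1/n}.
$$

For a full lattice $\Omega$ in a Euclidean space of dimension
$d\leq n$, put
$$
\vartheta(y)=\det\Omega\sum_{v\in\Omega}e^{-\pi|y-v|^2}
=\sum_{\xi\in\Omega^*}e^{-\pi|\xi|^2}e(\xi\cdot y),\qquad A_\Omega=\vartheta(0).
$$
Let $B=L^{n^{C'}}$ with $C'$ a large integer, and let
$p(x)=\sum_{l=1}^n\gamma_lx^l$ have coefficients in this space. We claim
that if $A_\Omega\leq L^{5n-d}$, then $p(x)$ is within $L+d$ of
$\Omega$ for some $x\in[B^{3d}]$. The lemma follows on taking
$\Omega=L^3\Z^n$ and $p(x)=(L^3\alpha_ix^{e_i})_i$, since then
$A_\Omega\leq L^{4n}$.

The claim is trivial for $d=0$. Let $d\geq1$ and $X=B^{3d}$, and suppose
that $p(x)$ is at distance more than $L$ from $\Omega$ for all
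$x\in[X]$. By Poisson summation, both
$\det\Omega\sum_ve^{-\pi|y-v|^2/2}$ and $\sum_\xi e^{-\pi|\xi|^2/2}$
are at most $2^{d/2}A_\Omega$. Hence $\vartheta(p(x))$ and
$\sum_{|\xi|>L}e^{-\pi|\xi|^2}$ are both at most
$e^{-\pi L^2/2}2^{d/2}A_\Omega\leq1/4$. Averaging over $x$, we find
$\xi\in\Omega^*$ with $0<|\xi|\leq L$ and
$$
|\E_{x\in[X]}e(\xi\cdot p(x))|\geq1/(2A_\Omega).
$$
Write $\xi=l_0\xi_0$ with $\xi_0$ primitive and $l_0\geq1$. Summing over
the multiples of $\xi_0$ gives $A_\Omega\geq1/|\xi_0|$, so
$l_0\leq LA_\Omega$. By Vinogradov's estimates there is $q\in[B]$ with
$\|q\xi_0\cdot\gamma_l\|_{\R/\Z}\leq BX^{-l}$ for all $l$. As $\xi_0$
is primitive, we can write
$$
q^l\gamma_l=v_l+\gamma_l'+\gamma_l'',\qquad v_l\in\Omega,\quad
\gamma_l'\perp\xi_0,\quad|\gamma_l''|\leq A_\Omega B^lX^{-l}.
$$
For $x\leq X/B^3$ we have $|\sum_l\gamma_l''x^l|\leq1$ and $qx\leq X$.
The lattice $\Omega'=\Omega\cap\xi_0^\perp$ has determinant
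$|\xi_0|\det\Omega$, so $A_{\Omega'}\leq LA_\Omega$. The claim now
follows from the induction hypothesis for $\Omega'$ and
$\sum_l\gamma_l'x^l$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pet}]
A \emph{family} is a finite set $\cF$ of non-zero polynomials in $y$,
with coefficients in $\Z[h_1,\ldots,h_l]$ and zero constant term.
Degrees refer to $y$. A \emph{step} with pivot $p_*\in\cF$ introduces a
new variable $h=h_{l+1}$ and replaces $\cF$ by
$$
\{(p-p_*)(y),\ (p-p_*)(y+h)-(p-p_*)(h):\,p\in\cF,\ p\neq p_*\}.
$$
It corresponds to the following operation on an average of
$\prod_{p\in\cF}g_p(x+p(y))$, with bounded $g_p$. We translate $x$ by
$-p_*(y)$ and remove $g_{p_*}$ by the Cauchy--Schwarz inequality,
duplicating $y$ into $y$ and $y+h$. The function attached to a new
member is the product of translates of the functions which gave rise to
it.

Fix $j$. Start with the family $\{\psi_i(y)+y^{k+1}:0\leq i\leq m\}$,
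which represents our average after a translation of $x$. Mark its
member $p_0=\psi_j+y^{k+1}$. We keep the marked member of maximal
degree. Choose $p_*\neq p_0$ of minimal degree in $\cF$ and, subject to
this, with $\deg(p_0-p_*)$ maximal. Then
$$
\deg(p-p_*)\leq\deg(p_0-p_*)\qquad(p\in\cF).
$$
This is clear if $\deg p_*<\deg p_0$. Otherwise all degrees in $\cF$
agree, and it follows from the choice of $p_*$. If $p_0-p_*$ is linear,
we stop. If not, we perform the step and mark $p_0-p_*$. This member
arises only once: setting $h=0$ shows that any other occurrence would
come from $p_0$, and would force $p_0-p_*$ to be linear. So the new
family has at least two members, and the marked one still carries
$f_j$.

For each degree, count the distinct leading coefficients in the family.
A step leaves these counts unchanged in degrees above $\deg p_*$, and
lowers the count in degree $\deg p_*$. So the process terminates. At
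the end, the unmarked members differ from the marked one by
$c_1(\h)y,\ldots,c_s(\h)y$, with non-zero polynomials $c_i$. Let $\cC$
consist of $1$ and the $c_i$ arising for all $j$, and let $r\geq1$ bound
the number of steps.

For (i), continue until the family is empty; each further step removes
one member. Let $s_1$ be the total number of steps, and let $\cF_l$ be
the family after $l$ steps. The corresponding average is
$$
\Sigma_l=\frac1{J^{l+1}}\sum_{n,h_1,\ldots,h_l}\ \prod_{\omega\in\{0,1\}^l}b(n+\omega\cdot\h)\
\E_{x\in Z}\prod_{p\in\cF_l}g_{p,\h}(x+p(y+tn,t\h)).
$$
Only $|\h|_\infty<J$ contributes. The Cauchy--Schwarz inequality in
$(x,\h)$ gives $\Sigma_l^2\ll\Sigma_{l+1}$. Since
$\Sigma_{s_1}=\|b\|_{U^{s_1}[J]}^{2^{s_1}}$, this proves (i).

For (ii), before each step replace $y$ by $y+th'$ and average over
$h'\in[H]$. Apply the Cauchy--Schwarz inequality in $(x,y)$, and then
translate $y$ back. The new variable takes the value $t(h''-h')$ with
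$h',h''$ uniform in $[H]$, and the error is $O(1/H)$. If $\Sigma$ is the
average in (ii), we obtain
$$
|\Sigma|^{2^r}\leq\E_\h\Big|\E_{x,y}f_j(x)\prod_{i=1}^sg_{i,\h}(x+c_i(t\h)y)\Big|+O(1/H).
$$
Here we make $s\geq2$ independent of $j$ by adding factors with $c_i=1$
and $g_{i,\h}=1$. The coordinates of $\h$ are independent and take each
value with probability at most $1/H$. So the $c_i(t\h)$ all lie in
$\cC_H$, outside an event of probability $O(1/H)$.

For such $\h$, take $z_1,\ldots,z_s$ uniform in $[K]^D$, and substitute
$$
x\mapsto x+\sum_i\iota(z_i),\qquad y\mapsto y-\sum_i\iota(z_i)/c_i(t\h).
$$
This costs $O(1/H)$ and makes the $i$th factor independent of $z_i$. By
\eqref{box} and H\"older's inequality, the $2^s$th power of the inner
average is at most $O(1/H)$ plus
$$
\E_{x\in Z}\E_{z^0,z^1}\prod_{\omega\in\{0,1\}^s}f_j\Big(x+\sum_iz_i^{\omega_i}\Big)
=\langle f_j,F\rangle,
$$
where
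$F(x)=\E_{z^0}\E_{z^1}\prod_{\omega\neq0}f_j(x-\omega\cdot z^0+\omega\cdot z^1)$.
This function lies in $\D_s$, with $\theta=z^0$, and (ii) follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} D. Altman and M. Sawhney, \textit{On polynomial progressions via transference}, preprint, arXiv:2506.13010.

\bibitem{ACK} G. I. Arkhipov, V. N. Chubarikov and A. A. Karatsuba, \textit{Trigonometric Sums in Number Theory and Analysis}, de Gruyter, Berlin, 2004.

\bibitem{BFT} W. Banks, K. Ford and T. Tao, \textit{Large prime gaps and probabilistic models}, Invent. Math., \textbf{233}(2023), 1471--1518.

\bibitem{Be} V. Bergelson, \textit{Weakly mixing PET}, Ergodic Theory Dynam. Systems, \textbf{7}(1987), 337--349.

\bibitem{BL} V. Bergelson and A. Leibman, \textit{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc., \textbf{9}(1996), 725--753.

\bibitem{BGS} B. Bychawski, B. G{\l}owacki and I. Spyrydonov, \textit{Further bounds in the polynomial Szemer\'edi theorem}, preprint, arXiv:2610.12032.

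\bibitem{CGS} P. Candela, D. Gonz\'alez-S\'anchez and B. Szegedy, \textit{Spectral algorithms in higher-order Fourier analysis}, preprint, 2025.

\bibitem{Fr} N. Frantzikinakis, \textit{Multiple correlation sequences and nilsequences}, Invent. Math., \textbf{202}(2015), 875--892.

\bibitem{FHK} N. Frantzikinakis, B. Host and B. Kra, \textit{The polynomial multidimensional Szemer\'edi theorem along shifted primes}, Israel J. Math., \textbf{194}(2013), 331--348.

\bibitem{Fu} H. Furstenberg, \textit{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math., \textbf{31}(1977), 204--256.

\bibitem{Go1} W. T. Gowers, \textit{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal., \textbf{11}(2001), 465--588.

\bibitem{Go2} W. T. Gowers, \textit{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. London Math. Soc., \textbf{42}(2010), 573--606.

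\bibitem{Gr} B. Green, \textit{On S\'ark\"ozy's theorem for shifted primes}, J. Amer. Math. Soc., \textbf{37}(2024), 1121--1201.

\bibitem{GT1} B. Green and T. Tao, \textit{New bounds for Szemer\'edi's theorem, II: A new bound for $r_4(N)$}, in Analytic Number Theory, Cambridge University Press, 2009, 180--204.

\bibitem{GT2} B. Green and T. Tao, \textit{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. (2), \textbf{175}(2012), 465--540.

\bibitem{KMTT} B. Krause, H. Mousavi, T. Tao and J. Ter\"av\"ainen, \textit{Quantitative bounds for sets lacking polynomial progressions with shifted prime difference}, preprint, arXiv:2608.19525.

\bibitem{LW} T. H. L\^e and J. Wolf, \textit{Polynomial configurations in the primes}, Int. Math. Res. Not., 2014; arXiv:1210.4659.

\bibitem{Le} J. Leng, \textit{Efficient equidistribution of nilsequences}, preprint, arXiv:2312.10772.

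\bibitem{LSS1} J. Leng, A. Sah and M. Sawhney, \textit{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, preprint, arXiv:2402.17994.

\bibitem{LSS2} J. Leng, A. Sah and M. Sawhney, \textit{Improved bounds for Szemer\'edi's theorem}, preprint, arXiv:2402.17995.

\bibitem{LP} H. Li and H. Pan, \textit{Difference sets and polynomials of prime variables}, Acta Arith., \textbf{138}(2009), 25--52.

\bibitem{LM1} N. Lyall and \'A. Magyar, \textit{Polynomial configurations in difference sets}, J. Number Theory, \textbf{129}(2009), 439--450.

\bibitem{LM2} N. Lyall and \'A. Magyar, \textit{Simultaneous polynomial recurrence}, Bull. London Math. Soc., \textbf{43}(2011), 765--785.

\bibitem{MTW} L. Matthiesen, J. Ter\"av\"ainen and M. Wang, \textit{Quantitative asymptotics for polynomial patterns in the primes}, preprint, arXiv:2405.12190.

\bibitem{O1} OpenAI, \textit{A power saving for polynomial differences at prime arguments}, preprint, 2026, \texttt{github.com/openai/math}.

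\bibitem{O2} OpenAI, \textit{Quasipolynomial bounds for arithmetic progressions}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Pe} S. Peluse, \textit{Bounds for sets with no polynomial progressions}, Forum Math. Pi, \textbf{8}(2020), e16.

\bibitem{Pr} S. Prendiville, \textit{Quantitative bounds in the polynomial Szemer\'edi theorem: the homogeneous case}, Discrete Anal., 2017:5.

\bibitem{RTTV} O. Reingold, L. Trevisan, M. Tulsiani and S. Vadhan, \textit{Dense subsets of pseudorandom sets}, Proc. 49th IEEE FOCS, 2008, 76--85.

\bibitem{Sa} A. S\'ark\"ozy, \textit{On difference sets of sequences of integers I, III}, Acta Math. Acad. Sci. Hungar., \textbf{31}(1978), 125--149 and 355--386.

\bibitem{SW} X. Shao and M. Wang, \textit{Quantitative bounds in a popular polynomial Szemer\'edi theorem}, Proc. Roy. Soc. Edinburgh Sect. A, 2025; arXiv:2505.16822.

\bibitem{TT} T. Tao and J. Ter\"av\"ainen, \textit{Quantitative bounds for Gowers uniformity of the M\"obius and von Mangoldt functions}, J. Eur. Math. Soc.; arXiv:2107.02158.

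\bibitem{WZ} T. D. Wooley and T. Ziegler, \textit{Multiple recurrence and convergence along the primes}, Amer. J. Math., \textbf{134}(2012), 1705--1732.

\end{thebibliography}
\end{document}
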